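\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\mathit{Hom}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\msh}{\mu\mathrm{sh}}
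\newcommand{\mhom}{\mu\mathit{hom}}
\newcommand{\hL}{\widehat{\Lambda}}
\def\co{\colon\thinspace}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title{Exact Lagrangians split over a cotangent factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a closed manifold and $W$ an arbitrary Liouville manifold. We show that the algebra of chains on the based loop space of a closed exact Lagrangian $L\subset T^*Q\times W$ is the tensor product of the corresponding algebras for $Q$ and for the homotopy fibre of $L\to Q$. Consequently $L$ has the mod $2$ cohomology of a product, its fundamental group is a product if it is torsion free, and $L$ is homotopy equivalent to a product if $L$ and $Q$ are aspherical. The main step is to extend the diagonal bimodule of the homotopy fibres from the diagonal of $Q\times Q$ to all of $Q\times Q$.
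\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our aim is to show that a cotangent factor in a Liouville manifold forces a matching factor in every closed exact Lagrangian. Let $Q$ be a closed connected $n$-manifold, let $W$ be the completion of a compact Liouville domain of dimension $2m$, and let
\[
L\subset T^*Q\times W
\]
be a closed connected embedded exact Lagrangian. We write $F_q$ for the homotopy fibre of $L\to Q$ over $q$, and $F$ for the one over a base point $q_0$.

We call $L$ a \emph{brane} if $Q$ and $L$ are oriented, $w_2(L)-w_2(Q)$ is pulled back from $W$, and the Maslov class of $L$ vanishes for the product of the standard complex volume form on $T^*Q$ with one on $W$. For branes we may use the coefficient ring $\bk=\bZ$. For arbitrary $L$ we use $\bk=\bF_2[u^{\pm1}]$, with $u$ of degree $1$. We write $\Loc(Y)$ for the $\infty$-category of local systems of complexes of $\bk$-modules on a space $Y$. When $Y$ is connected, this is the category of modules over $C_{-*}(\Omega Y)$.

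\begin{thm}\label{thm:main}
The space $F$ is connected, and the local system of categories $q\mapsto \Loc(F_q)$ on $Q$ is constant. The resulting equivalence $\Loc(Q\times F)\simeq\Loc(L)$ can be chosen to be the identity over $q_0$ and to preserve the constant local system. In particular, there are quasi-isomorphisms of differential graded algebras over $\bk$
\begin{align}
C_{-*}(\Omega L)&\simeq C_{-*}(\Omega Q)\otimes C_{-*}(\Omega F),\label{eq:loops}\\
C^*(L)&\simeq C^*(Q)\otimes C^*(F).\label{eq:cochains}
\end{align}
\end{thm}

\begin{rem}
Abouzaid proved in \cite{A1} that a cotangent fibre generates the wrapped Fukaya category of $T^*Q$, so that the Floer theory of $T^*Q$ is governed by $C_{-*}(\Omega Q)$. Following Fukaya--Seidel--Smith \cite{FSS} and Nadler \cite{Na}, he and Kragh \cite{A2,Kr} went on to show that closed exact Lagrangians in $T^*Q$ are homotopy equivalent to $Q$. For branes, this is the case of Theorem \ref{thm:main} in which $W$ is a point; see Corollary \ref{cor:brane}. Already in that case, a product decomposition up to Hamiltonian isotopy fails, according to the recent preprint \cite{OAI}.
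\end{rem}

The projection $L\to Q$ may have arbitrary singularities, and there is no topological reason for its homotopy fibre to have finite dimensional homology. The first set of consequences needs no assumption on orientations, Maslov classes or Chern classes, and $W$ need not be Weinstein.

\begin{cor}\label{cor:general}
Let $L\subset T^*Q\times W$ be any closed connected exact Lagrangian.
\begin{enumerate}
\item The restriction $H^*(L;\bF_2)\to H^*(F;\bF_2)$ is onto. Hence $H^*(L;\bF_2)$ is isomorphic to $H^*(Q;\bF_2)\otimes H^*(F;\bF_2)$ as a graded module over $H^*(Q;\bF_2)$.
\item The group $\pi_1F$ is finitely generated and injects into $\pi_1L$. If it has no non-trivial finite normal subgroup, for instance if $\pi_1L$ is torsion free, then $\pi_1L\cong\pi_1Q\times\pi_1F$.
\item If $L$ and $Q$ are aspherical, then $L$ is homotopy equivalent to $Q\times F$ over $Q$.
\item If $n,m>0$, then $L$ admits no metric of negative sectional curvature.
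\item If $Q=S^1$, $m=2$ and $L$ is orientable, then $L$ is diffeomorphic to the product of a circle and a surface.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:brane}
If $L$ is a brane, then $H^*(F;\cM)\cong H_{m-*}(F;\cM)$ for every local system $\cM$ on $F$. If moreover $L$ is simply connected, then it has the rational homotopy type of $Q\times F$.
\end{cor}

\begin{cor}\label{cor:families}
Let $P\to Q$ be a smooth bundle with closed connected fibres, and let $P\to W$ be a smooth map which embeds each fibre as an exact Lagrangian. Then Theorem \ref{thm:main} and Corollary \ref{cor:general} apply to $P\to Q$. If the fibres are aspherical, the bundle is fibre homotopy trivial.
\end{cor}

\begin{rem}
The closest earlier results for general $W$ concern the special Lagrangians of Corollary \ref{cor:families}, which are fibre bundles by assumption. Hu, Lalonde and Leclercq \cite{HLL} showed that the monodromy of such a family acts trivially on mod $2$ homology. Porcelli \cite{Po} showed that it is homotopic to the identity for aspherical fibres, and proved mod $2$ cohomological splitting over spheres and tori. For arbitrary $L$ and $Q=S^1$, finite generation of $\pi_1F$ is in the spirit of Damian's use of Novikov homology \cite{Da}. When $W$ is Weinstein, $Q$ is simply connected and $L$ is a brane, a splitting of $H^*(L)$ is suggested by the degree argument of \cite{FSS} and the K\"unneth formula of \cite{GPS}.
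\end{rem}

\begin{rem}
We do not prove that $L$ is always homotopy equivalent to $Q\times F$, and we do not know whether our equivalence can be made to respect tensor products. Exactness cannot be dropped. A path in $U(2)$ from the identity to the exchange of coordinates moves the Clifford torus back to itself, and its suspension is a Lagrangian in $T^*S^1\times\bC^2$ which violates Corollary \ref{cor:general}(1).
\end{rem}

The following picture motivates the proof, although it is not used in it. Intersecting $L$ with $T^*_qQ\times W$ gives an immersed Lagrangian $L_q$ in $W$. As in \cite{A1}, moving the cotangent fibre does not change the Floer theory, so the Floer complexes of the pairs $(L_q,L_{q'})$ form a local system on $Q\times Q$. Its restriction to the diagonal computes the Floer complex of $L$ with itself. If one allows coefficients on path spaces, as in \cite{BC}, this forces the restriction to be the diagonal bimodule of $F_q$. Freezing $q$ and moving $q'$ then identifies all the categories $\Loc(F_{q'})$ with one of them.

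We carry this out with sheaves. Say that a map $Y\to Q$ with homotopy fibres $Y_q$ is \emph{Morita constant} if there are $\bk$-linear colimit preserving functors
\[
\Phi_q\co\Loc(Y_{q_0})\to\Loc(Y_q),
\]
forming a morphism of local systems of categories on $Q$ with constant source, such that $\Phi_{q_0}$ is isomorphic to the identity. Since $Q$ is connected, each $\Phi_q$ is then an equivalence. In Section \ref{sec:model} we define \emph{gapped} and \emph{admissible} Legendrians, and prove:

\begin{prop}\label{prop:model}
There are a manifold $N$, a closed admissible gapped Legendrian $\Lambda\subset J^1(Q\times N)$, and maps $\iota\co L\to\Lambda$ and $r\co\Lambda\to L$ over $Q$ such that $r\circ\iota$ is the identity.
\end{prop}

The main work is done in Section \ref{sec:kernel}:

\begin{prop}\label{prop:constant}
If $\Lambda\subset J^1(Q\times N)$ is closed, admissible and gapped, then $\Lambda\to Q$ is Morita constant.
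\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Phi'_q$ be the functors which these propositions provide for $\Lambda$. The composites $\Phi_q=\iota_q^*\circ\Phi'_q\circ r_{q_0}^*$ show that $L\to Q$ is Morita constant. Taking the limit over $Q$ gives an equivalence $\Phi\co\Loc(Q\times F)\to\Loc(L)$. The local system $\Phi^{-1}(\bk)$ restricts to $\bk$ on $\{q_0\}\times F$, so it is invertible. After precomposing $\Phi$ with the tensor product by it, we may assume that $\Phi(\bk)=\bk$.

Taking fibrewise endomorphisms of $\bk$, we find that $q\mapsto C^*(F_q)$ is a constant local system of algebras. Its global sections give \eqref{eq:cochains}. It also follows that $\pi_1Q$ acts trivially on $\pi_0F$. This action is transitive because $L$ is connected, so $F$ is connected.

Let $i$ denote the map from $F$ to either $Q\times F$ or $L$. The functor $\Phi$ commutes with $i^*$, hence with its left adjoint $i_!$. For a point $x\in F$, the endomorphism algebras of the two objects $i_!x_!\bk$ are the two sides of \eqref{eq:loops}.
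\end{proof}

By construction, \eqref{eq:loops} restricts on $C_{-*}(\Omega F)$ to the map induced by $i$. It also respects the decompositions of both sides indexed by $\pi_1Q$, because $i^*i_!$ is the colimit over $\Omega Q$ of the monodromy functors. We use these two facts in Section \ref{sec:topology} to derive the corollaries.

\begin{rem}
Several tools are borrowed. Local systems of infinite rank were applied to nearby Lagrangians in \cite{A2}. The doubling of a Legendrian is due to Guillermou \cite{Gu}, and the sheaf recording morphisms at all action levels to Tamarkin \cite{Ta}. Its relation to Sato's triangle appears in \cite{Gu,Ike,KL}. Thickening a Liouville manifold inside a cosphere bundle, passing to the Lagrangian Grassmannian bundle, and exploiting a gap in the lengths of chords are ideas of Shende \cite{Shende} and Nadler--Shende \cite{NS}.
\end{rem}

\section{The Legendrian model}\label{sec:model}

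\subsection{Gapped Legendrians}
For a manifold $B$, we equip $J^1B=T^*B\times\bR$ with the contact form $dt+\lambda_B$, where $\lambda_B$ is the canonical form. We identify it with the part $\{\tau>0\}$ of the cosphere bundle of $B\times\bR$, where $\tau$ is dual to $t$, by sending $(b,p,t)$ to the ray through $(b,t;p,1)$. We write $T_c$ for translation by $c$ in the variable $t$.

\begin{defin}
A closed Legendrian $\Lambda\subset J^1(Q\times N)$ is \emph{gapped} if there is $\eta>0$ such that:
\begin{enumerate}
\item[(G1)] $\Lambda$ has no Reeb chord of length at most $20\eta$;
\item[(G2)] whenever two points of $\Lambda$ have the same image in $T^*N$, their last coordinates satisfy $|t-t'|\notin[\eta,20\eta]$.
\end{enumerate}
\end{defin}

In (G2) the two points may lie over different points of $Q$. By compactness, both conditions persist under $C^1$-small perturbations.

The microsheaves supported on $\Lambda$ form a local system of categories $\msh_\Lambda$ on $\Lambda$, whose fibre is the category of $\bk$-modules \cite{Gu,NS}. It is classified by a map $\Lambda\to B\Pic(\bk)$.

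\begin{defin}
The Legendrian $\Lambda$ is \emph{admissible} if this map factors up to homotopy through the projection $\Lambda\to N$.
\end{defin}

\begin{example}
If $W=T^*N$, the Legendrian lift of $L$ has no Reeb chords, and it is gapped for any $\eta$ larger than the oscillation of a primitive on $L$. The rest of this section imitates this situation for general $W$.
\end{example}

\subsection{A bundle over $W$ inside a jet space}
Let $\lambda$ be the Liouville form of $W$, let $\omega=d\lambda$, and let $W_0\subset W$ be a compact Liouville domain whose completion is $W$. Choose a vector bundle $\nu$ on $Q$ with $TQ\oplus\nu\cong\bR^a$ and $a\geq3$. Let $E\to W$ be the bundle of Lagrangian subspaces of $TW\oplus\bC^a$; when $\bk=\bZ$ we use oriented subspaces. Write $T^vE$ for its vertical tangent bundle and $V\to E$ for the tautological bundle. Set
\[
N=E\times\bR^a .
\]
Let $C$ be the sphere bundle of $V\oplus\bR$ over $E|_{W_0}$. The projection $\rho\co C\to W_0$ has closed fibres of dimension $\dim N-m$.

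\begin{lem}\label{lem:coisotropic}
There is an embedding $e\co C\to J^1N$ such that $e^*(dt+\lambda_N)=\rho^*\lambda$.
\end{lem}

\begin{proof}
We omit pullbacks from the notation. Choose a connection on $E\to W$, and a metric and compatible connection on $V\to E$. They determine a horizontal distribution for $V\to W$, which is tangent to the zero section $E$ and annihilated by $d|v|^2$. Let $E'\subset T^*V$ be the annihilator of this distribution, equipped with the form
\[
\lambda'=\lambda+\lambda_V|_{E'}.
\]
Along $E$, the form $d\lambda'$ is the direct sum of $\omega$ and the standard form in the splitting
\begin{equation}\label{eq:splitting}
TE'|_E=TW\oplus\bigl((T^vE\oplus V)\otimes\bC\bigr).
\end{equation}
So $d\lambda'$ is symplectic near $E$, it restricts to $\omega$ on $E$, and the symplectic normal bundle $TE^\perp/(TE\cap TE^\perp)$ is $V\otimes\bC$.

We also embed $E$ in $T^*N$ as the graph of $\lambda$ in $T^*E\times\{0\}$. The form $\lambda_N$ restricts to $\lambda$ on this graph. The symplectic normal bundle is $(TW,-\omega)\oplus\bC^a$. It contains $V$ as a Lagrangian subbundle, after conjugating $\bC^a$, and is therefore isomorphic to $V\otimes\bC$.

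Two embeddings which induce the same form of constant rank and have isomorphic symplectic normal bundles have symplectomorphic neighbourhoods \cite{Ma}. We obtain a symplectic embedding $\psi$ of a tubular neighbourhood of $E\subset E'$ into $T^*N$, which is the given embedding on $E$. The closed form $\lambda'-\psi^*\lambda_N$ pulls back to zero on $E$, so it equals $df$ for a function $f$.

Write $C=\{(v,s): |v|^2+s^2=R^2\}$ with $R$ small, and map it to $E'$ by the fibrewise Whitney immersion
\[
w(v,s)=\bigl(v,\ \tfrac{s}{2}\,d|v|^2\bigr).
\]
Its only double points are the pairs $(0,\pm R)$, and $w^*\lambda'=\lambda-s^2ds$. The map
\[
e=\bigl(\psi\circ w,\ f\circ w+s^3/3\bigr)
\]
separates these pairs, and pulls $dt+\lambda_N$ back to $\lambda$.
\end{proof}

The Reeb field $\partial_t$ is nowhere tangent to $e(C)$. Indeed, a vector $X$ mapping to it would lie in the kernel of $\rho^*\omega$, so that $d\rho(X)=0$, and would also satisfy $\lambda(d\rho(X))=1$. Since $C$ is compact, there is $\epsilon>0$ such that
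\begin{equation}\label{eq:collar}
(c,t)\mapsto T_t\,e(c)\quad\text{embeds } C\times[-\epsilon,\epsilon] \text{ in } J^1N.
\end{equation}

\subsection{Lifting the Lagrangian}

\begin{proof}[Proof of Proposition \ref{prop:model}]
Set $\eta=\epsilon/21$, and let $h$ be a primitive of $\lambda_Q+\lambda$ on $L$. Applying the negative Liouville flow of $T^*Q\times W$ does not change the map $L\to Q$. We may therefore assume that $L$ lies over the interior of $W_0$ and that the oscillation of $h$ is less than $\eta$.

Let $\Lambda=L\times_{W_0}C$, a closed manifold of dimension $n+\dim N$. Writing $x_Q$ for the image of $x\in L$ in $T^*Q$, consider the map
\[
\Lambda\to T^*Q\times J^1N=J^1(Q\times N),\qquad (x,c)\mapsto\bigl(x_Q,\ T_{-h(x)}\,e(c)\bigr).
\]
The contact form pulls back to $\lambda_Q+\lambda-dh=0$. A vector in the kernel of the differential has zero component along $C$ by \eqref{eq:collar}. Its component along $L$ then maps to zero in both $W$ and $T^*Q$. So the map is a Legendrian immersion.

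Suppose that $(x,c)$ and $(x',c')$ have the same image in $T^*N$ and that $|t-t'|\leq20\eta$. Then $e(c)$ and $e(c')$ differ by a translation of size at most $21\eta=\epsilon$, so $c=c'$. Hence $|t-t'|=|h(x)-h(x')|<\eta$, which proves (G2). If in addition $x_Q=x'_Q$, then $x$ and $x'$ have the same image in $T^*Q\times W$, so they coincide. This proves that $\Lambda$ is embedded and satisfies (G1).

Let $r\co\Lambda\to L$ be the projection. Since $T(T^*Q)\cong TQ\otimes\bC$, the bundle $TL\oplus\nu$ is a Lagrangian subbundle of $TW\oplus\bC^a$ along $L$. It defines a lift of $L\to W_0$ to $E$. Together with the pole $(0,R)$ of each sphere, this gives a section $\iota$ of $r$. Admissibility is Lemma \ref{lem:admissible}.
\end{proof}

\section{Construction of the kernel}\label{sec:kernel}

In this section we prove Proposition \ref{prop:constant}. Fix real analytic structures on $Q$ and $N$. After a small Legendrian isotopy, we may assume that $\Lambda$ is real analytic (see \cite{CE}) and that its projection to $Q\times N\times\bR$ has finite fibres, as holds for an open dense set of Legendrians. This affects neither the hypotheses nor the homotopy class of $\Lambda\to Q$.

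\subsection{Sheaves in families}
Sheaves take values in the derived $\infty$-category of $\bk$-modules, with no boundedness assumption. We write $\sHom$ for the sheaf of morphisms and $\MS$ for the microsupport. We use the following results of \cite[Chapters IV--VI and VIII]{KS}; see \cite{RS,NS} for this generality.

\begin{enumerate}
\item[(S1)] If $\MS(\cF)\cap\MS(\cG)$ lies in the zero section, then $\MS\,\sHom(\cF,\cG)\subset\MS(\cG)-\MS(\cF)$. If $f$ is proper on the support of $\cF$, then each covector in $\MS(f_*\cF)$ pulls back to an element of $\MS(\cF)$ at some point. A sheaf is locally constant exactly when its microsupport lies in the zero section. Having microsupport in a given closed conic set is preserved by limits.
\item[(S2)] Let $\sigma$ be the covector coordinate on an interval $(\alpha,\alpha')$. If a sheaf on $M\times(\alpha,\alpha')$ has microsupport in $\{\sigma\leq0\}$, then for $U\subset M$ open, its sections over $U\times(\alpha,\alpha'')$ do not depend on $\alpha''\in(\alpha,\alpha']$.
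\item[(S3)] (Sato's triangle.) For a closed embedding $j$ with relative dualising sheaf $\omega_j$, the cone of $j^*\cF\otimes\omega_j\to j^!\cF$ is the direct image of the microlocalisation of $\cF$ from the conormal sphere bundle. For the diagonal and the sheaf $\sHom(\pr_1^*\cF,\pr_2^!\cG)$, this microlocalisation is $\mhom(\cF,\cG)$, the sheaf of morphisms between the associated microsheaves. For any map $j$ which is non-characteristic for $\cF$, the morphism $j^*\cF\otimes\omega_j\to j^!\cF$ is an isomorphism.
\item[(S4)] For a closed conic subanalytic isotropic set $\Sigma$, there is a triangulation, which may be chosen compatible with a given closed analytic submanifold, such that every sheaf with microsupport in $\Sigma$ is constant on open simplices. Stalks of such sheaves are sections over open stars, so they commute with limits.
\end{enumerate}

Since $\Lambda$ is admissible, we may fix $\beta\co N\to B\Pic(\bk)$ and an identification of $\beta$-twisted microsheaves on $\Lambda$ with local systems on $\Lambda$. The sheaves we construct on $Q\times N\times\bR$ will be $\beta$-twisted. They are ordinary sheaves locally, and $\sHom$ between two of them is an ordinary sheaf.

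Let $Y\to Q$ be a fibration and $M$ a manifold. A \emph{$Y$-family of sheaves} on $Q\times M$ is an object of
\[
\lim_U\ \Fun\bigl(Y|_U,\ \Sh(U\times M)\bigr),
\]
where $U$ ranges over the open balls in $Q$.Equivalently, it is a sheaf with values in the local system of categories $q\mapsto\Loc(Y_q)$. Thus a family $\cA$ has a member $\cA_y$ on $U\times M$ for each $y\in Y|_U$. Operations which are local over $Q$ are applied to each member, and a bound on the support or microsupport of a family is a common bound for its members. When $M$ is a point, locally constant families are the same as local systems on $Y$. Families of microsheaves are defined in the same way; on $\Lambda$, they are the local systems on $Y\times_Q\Lambda$.

For $\cN\in\Loc(Y)$, the sheaves $\lim_{y\in Y|_U}\Hom(\cN_y,\cA_y)$ glue to an ordinary sheaf $\cA^\cN$ on $Q\times M$. This operation commutes with cones, with direct images in the factor $M$, and with restriction to open sets. By (S1), it preserves bounds on the microsupport. For a locally constant family on $Q$ we have
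\begin{equation}\label{eq:test}
\Gamma(Q;\cA^\cN)=\Hom_{\Loc(Y)}(\cN,\cA).
\end{equation}

The following form of Guillermou's doubling theorem is proved in Appendix \ref{sec:doubling}.

\begin{prop}\label{prop:doubling}
Suppose that $\Lambda$ has no Reeb chord of length at most $c$, where $c>0$. Every $Y$-family of microsheaves on $\Lambda$ is the microlocalisation along $\Lambda$ of a compactly supported $Y$-family of sheaves on $Q\times N\times\bR$, whose microsupport at infinity lies in $\Lambda\cup T_c\Lambda$.
\end{prop}

\subsection{A local system over $Q\times Q$}
Replace $\Lambda\to Q$ by a fibration $\hL\to Q$, and set
\[
Z=\hL\times_Q\hL,\qquad \cD=\Delta_!\bk\in\Loc(Z),
\]
where $\Delta\co\hL\to Z$ is the diagonal and $\Delta_!$ is left adjoint to pullback. The stalk of $\cD$ at a pair $(x,y)$ over $q$ is the complex of chains on the space of paths from $x$ to $y$ in $\hL_q$. So $\cD$ restricts on $\hL_q\times\hL_q$ to the kernel of the identity functor of $\Loc(\hL_q)$. Our goal is to extend $\cD$ from $Z$ to $\hL\times\hL$.

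Since $\hL\times_Q\Lambda\simeq Z$, we may view $\cD$ as a $\hL$-family of microsheaves on $\Lambda$. Let $\cF$ and $\cG$ be the families which Proposition \ref{prop:doubling} associates to it for $c=5\eta$ and $c=10\eta$.

Let $I=(-3\eta,3\eta)$, with coordinate $\delta$ and covector $\sigma$, and write $I_-=(-3\eta,-\eta)$ and $I_+=(\eta,3\eta)$. Consider the maps from $Q\times Q\times N\times\bR\times I$ to $Q\times N\times\bR$ given by
\[
f(q,q',b,t,\delta)=(q,b,t),\qquad g(q,q',b,t,\delta)=(q',b,t-\delta).
\]
We define $\widetilde\cH$ to be the direct image of $\sHom(f^*\cF,g^*\cG)$ on $Q\times Q\times I$. It is a family for the fibration $\hL\times\hL\to Q\times Q$. Performing the same construction with a single variable $q=q'$ gives a $Z$-family $\cH$ on $Q\times I$.

\begin{lem}\label{lem:support}
The family $\widetilde\cH$ has microsupport in $\{\sigma\leq0\}$, and is locally constant over $I_-$ and over $I_+$. The microsupport of $\cH$ lies in a closed conic subanalytic isotropic set $\Sigma\subset\{\sigma\leq0\}$, which contains no covector $(q,\delta;0,\sigma)$ with $\delta\neq0$ and $\sigma\neq0$.
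\end{lem}

\begin{proof}
Covectors in $\MS(f^*\cF)$ have $\sigma=0$, while non-zero covectors in $\MS(g^*\cG)$ have $\sigma=-\tau<0$. So the estimate for $\sHom$ in (S1) applies. The estimate for direct images applies too, because $\cF$ has compact support. We find that each non-zero covector in $\MS(\widetilde\cH)$ is a positive multiple of
\[
(q,q',\delta;\,-p,\,p',\,-1),\qquad \delta=t-t',
\]
for points $(q,p,\zeta,t)\in\Lambda\cup T_{5\eta}\Lambda$ and $(q',p',\zeta,t')\in\Lambda\cup T_{10\eta}\Lambda$ with the same $\zeta\in T^*N$. By (G2), $\delta$ is the sum of one of the numbers $0,\ 5\eta,\ -5\eta,\ -10\eta$ and a number of absolute value either less than $\eta$ or greater than $20\eta$. As $|\delta|<3\eta$, both points lie on $\Lambda$, and $|\delta|<\eta$. This proves the first claim.

In the same way, $\MS(\cH)$ lies in the union $\Sigma$ of the zero section and the rays through
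\[
(q,\ t-t';\ p'-p,\ -1),
\]
for pairs of points of $\Lambda$ with the same image in $Q\times T^*N$ and $|t-t'|\leq\eta$. These pairs form a compact subanalytic set. The canonical form $(p'-p)\,dq-d(t-t')$ vanishes on it, being the difference of the two pullbacks of the contact form. So $\Sigma$ is closed, subanalytic and isotropic. Finally, a pair with $p=p'$ and $t\neq t'$ is excluded by (G1).
\end{proof}

For a sheaf or family $\cA$ on $M\times I$, define
\[
J(\cA)=\Cone\bigl(\pr_*\cA\to\pr_*(\cA|_{M\times I_+})\bigr),
\]
where $\pr$ denotes projection to $M$.

\begin{lem}\label{lem:kernel}
The family $\cK=J(\widetilde\cH)$ is locally constant, hence a local system on $\hL\times\hL$. Its restriction to $Z$ is $J(\cH)$.
\end{lem}

\begin{proof}
By (S2), $\pr_*\widetilde\cH$ is the direct image of the restriction of $\widetilde\cH$ over $I_-$. Both terms of the cone are therefore locally constant, by Lemma \ref{lem:support}.

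Let $d$ be the diagonal embedding of $Q$, or its product with another manifold. The functor $d^!$ commutes with direct images, and $d^!\sHom(f^*\cF,g^*\cG)=\sHom(d^*f^*\cF,d^!g^*\cG)$. As $g^*\cG$ is constant in the first variable, $d^!g^*\cG=d^*g^*\cG\otimes\omega_d$. Hence $d^!\cK=J(\cH)\otimes\omega_d$. Since $\cK$ is locally constant, we also have $d^!\cK=d^*\cK\otimes\omega_d$.
\end{proof}

\begin{example}
Let $N$ be a point and $\Lambda$ the zero section. Then $\cF$ and $\cG$ are the constant sheaves on $Q\times[0,5\eta)$ and $Q\times[0,10\eta)$, extended by zero. The sheaf $\cH$ is the extension by zero of the constant sheaf on $Q\times(0,3\eta)$, and $J(\cH)=\bk$.
\end{example}

\subsection{The restriction to the diagonal}
We now compare $J(\cH)$, which accounts for all action levels in $I$, with the contribution of the single level $\delta=0$. For a sheaf or family $\cA$ on $M\times I$, let $i_0$ be the inclusion of $M\times\{0\}$, and set
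\[
\Psi(\cA)=\Cone\bigl(i_0^*\cA\to i_0^!\cA[1]\bigr).
\]
This functor commutes with proper direct images in the factor $M$. We write $\pi$ for the projection $\Lambda\to Q$.

\begin{lem}\label{lem:sato}
There is an isomorphism of $Z$-families $\Psi(\cH)\cong\pi_*\bigl(\mhom(\cF,\cG)|_\Lambda\bigr)$.
\end{lem}

\begin{proof}
Work over a ball $U\subset Q$, and let $M=U\times N\times\bR$. The map
\[
j\co M\times I\to M\times M,\qquad (z,\delta)\mapsto(z,T_{-\delta}z),
\]
is non-characteristic for $\sHom(\pr_1^*\cF_x,\pr_2^!\cG_y)$, because $\tau>0$ on the non-zero part of $\MS(\cG_y)$. Applying $j^!$ to this sheaf gives $\sHom(f^*\cF_x,g^*\cG_y)[1]$, and $j\circ i_0$ is the diagonal. By (S3), $\Psi\,\sHom(f^*\cF_x,g^*\cG_y)$ is therefore the direct image of $\mhom(\cF_x,\cG_y)$ from the cosphere bundle of $M$. There $\mhom$ is supported on $\Lambda$, since $\Lambda$, $T_{5\eta}\Lambda$ and $T_{10\eta}\Lambda$ are disjoint by (G1). Pushing forward to $U$ gives the result, naturally in $U$, $x$ and $y$.
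\end{proof}

The family $\Psi(\cH)$ is usually not locally constant, as it sees the actual fibres of $\pi$. Nonetheless, no local system on $Z$ can distinguish it from $J(\cH)$. This is where we use that $Q$ is closed.

\begin{lem}\label{lem:compare}
There is an isomorphism $\Gamma(Q;J(\cH)^\cN)\cong\Gamma(Q;\Psi(\cH)^\cN)$, natural in $\cN\in\Loc(Z)$.
\end{lem}

\begin{proof}
Let $\cP$ be the direct image of the ordinary sheaf $\cH^\cN$ under $Q\times I\to I$. The left hand side is $J(\cP)$. The operation $\cA\mapsto\cA^\cN$ is a limit, so it commutes with $i_0^!$. On families with microsupport in $\Sigma$ it also commutes with $i_0^*$, by (S4). Since $Q$ is compact, the right hand side is therefore $\Psi(\cP)$.

We have $\MS(\cH^\cN)\subset\Sigma$. By (S1) and Lemma \ref{lem:support}, $\cP$ is locally constant away from $0$ and has microsupport in $\{\sigma\leq0\}$. Sato's triangle on the interval gives
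\[
\Psi(\cP)\cong(\Gamma_{\{\delta\geq0\}}\cP)_0[1]\ \oplus\ (\Gamma_{\{\delta\leq0\}}\cP)_0[1].
\]
The first summand vanishes because $d\delta$ is not in the microsupport. By local constancy away from $0$, the second is the cone of $\Gamma(I;\cP)\to\Gamma(I_+;\cP)$, which is $J(\cP)$.
\end{proof}

\begin{lem}\label{lem:diagonal}
The restriction of $\cK$ to $Z$ is isomorphic to $\cD$.
\end{lem}

\begin{proof}
By \eqref{eq:test} and Lemmas \ref{lem:kernel}, \ref{lem:sato} and \ref{lem:compare}, we have
\[
\Hom_{\Loc(Z)}(\cN,\cK|_Z)\cong\Gamma\Bigl(Q;\bigl(\pi_*\mhom(\cF,\cG)|_\Lambda\bigr)^\cN\Bigr),
\]
naturally in $\cN$. Both $\cF$ and $\cG$ microlocalise to $\cD$. So $\mhom(\cF_x,\cG_y)$ is the local system on $\pi^{-1}(U)$ with stalk $\Hom(\cD_{x,\ell},\cD_{y,\ell})$ at $\ell$. The right hand side is thus the limit of
\[
\Hom(\cN_{x,y}\otimes\cD_{x,\ell},\ \cD_{y,\ell})
\]
over the space of triples $(x,y,\ell)\in\hL\times_Q\hL\times_Q\Lambda$. We may replace the last factor by $\hL$. Writing $p_{12},p_{13},p_{23}$ for the three projections to $Z$, this limit is
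\[
\Hom(p_{12}^*\cN\otimes p_{13}^*\cD,\ p_{23}^*\cD).
\]
Let $\kappa(x,y)=(x,y,x)$. Base change gives $p_{13}^*\cD=\kappa_!\bk$, and the projection formula gives $p_{12}^*\cN\otimes\kappa_!\bk=\kappa_!\cN$. The limit is therefore $\Hom(\cN,\kappa^*p_{23}^*\cD)$. The map $p_{23}\circ\kappa$ exchanges the two factors of $Z$, and so preserves $\cD$. Hence $\cK|_Z$ and $\cD$ represent the same functor on $\Loc(Z)$, and the Yoneda lemma applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:constant}]
Restrict $\cK$ to $\hL_{q_0}\times\hL$, and define $\Phi_q\co\Loc(\hL_{q_0})\to\Loc(\hL_q)$ by
\[
\Phi_q(\cM)_y=\operatorname*{colim}_{x\in\hL_{q_0}}\ \cM_x\otimes\cK_{x,y}.
\]
Since $\cK$ is a local system on the total space, these functors form a morphism of local systems of categories on $Q$ with constant source. By Lemma \ref{lem:diagonal}, $\Phi_{q_0}$ is the identity.
\end{proof}

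\section{From categories to topology}\label{sec:topology}

\subsection{Arbitrary exact Lagrangians}
Here $\bk=\bF_2[u^{\pm1}]$. We write $G=\pi_1Q$, $K=\pi_1F$ and $\Pi=\pi_1L$.

\begin{proof}[Proof of Corollary \ref{cor:general}]
(1) Since $q\mapsto C^*(F_q;\bk)$ is constant, the restriction $H^0(L;\bk)\to H^0(F;\bk)$ is onto. This map is the product over $j$ of the restrictions $H^j(L;\bF_2)\to H^j(F;\bF_2)$. The rest is the Leray--Hirsch theorem.

(2) Taking cohomology in degree zero in \eqref{eq:loops} gives an isomorphism of ungraded rings
\[
\theta\co H_*(\Omega Q;\bF_2)\otimes H_*(\Omega F;\bF_2)\to H_*(\Omega L;\bF_2).
\]
It is induced by $i$ on the second factor, and it respects the decompositions indexed by $G$. In particular $\bF_2[K]\to\bF_2[\Pi]$ is injective, so $1\to K\to\Pi\to G\to1$ is exact.

Let $u_g$ be the image of $\theta(g\otimes1)$ in the quotient ring $H_0(\Omega L;\bF_2)=\bF_2[\Pi]$. Then $g\mapsto u_g$ is a homomorphism to the group of units. Each $u_g$ commutes with $K$ and is supported on the coset of $K$ over $g$. It follows that $\bF_2[\Pi]\cong\bF_2[G]\otimes\bF_2[K]$. So $\bF_2[K]$ is a quotient of a finitely generated algebra, and $K$ is finitely generated.

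Suppose now that $K$ has no non-trivial finite normal subgroup. The subgroup $A\subset K$ of elements with finitely many conjugates is then torsion free and abelian \cite[Section 4.1]{Pa}. The support of $u_g$ is a finite set invariant under conjugation by $K$, so it is centralised by a subgroup of finite index in $K$. If $\gamma$ lies in this support, the unit $u_g\gamma^{-1}$ is therefore supported in $A$, and hence is a unit of $\bF_2[A]$. Such units are elements of $A$. We conclude that $u_g\in\Pi$. Thus $g\mapsto u_g$ is a section which centralises $K$, and $\Pi\cong G\times K$.

(3) Whenever $F$ is aspherical and $K$ is torsion free, the projection $\Pi\to K$ from (2) defines a map $L\to Q\times BK$ over $Q$ which is an equivalence on homotopy fibres. Both conditions hold if $L$ and $Q$ are aspherical.

(4) Suppose that $L$ is aspherical. As $H_*(\Omega F;\bF_2)$ injects into $H_*(\Omega L;\bF_2)$, it is concentrated in degree zero. So the universal cover of $F$ is acyclic mod $2$, and $H^*(F;\bF_2)=H^*(K;\bF_2)$. By (1), the top degree of this cohomology is $m$. Since $0<m<\dim L$, the group $K$ is neither trivial nor all of $\Pi$. By (2), $\Pi$ is a product of two non-trivial torsion free groups, so it contains $\bZ^2$. Preissmann's theorem then excludes negative curvature.

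(5) We use the Poincar\'e conjecture and standard results from \cite{He}. If $K$ is trivial, then $\Pi=\bZ$ and $L\cong S^1\times S^2$. Otherwise $\Pi$ has a non-trivial finitely generated normal subgroup of infinite index, so it is neither infinite cyclic nor a non-trivial free product. Then $L$ is irreducible and aspherical. By Stallings' fibration theorem, it is a surface bundle over the circle with fibre group $K$. By (2) the monodromy is an inner automorphism of $K$, so it is isotopic to the identity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:families}]
Choose a smooth function $h$ on $P$ which restricts to a primitive of $\lambda$ on each fibre. The form $dh-\lambda$ vanishes along the fibres, so it defines a map $P\to T^*Q$ over $Q$. Together with the given map to $W$, this embeds $P$ in $T^*Q\times W$, and $\lambda_Q+\lambda$ pulls back to $dh$. So $P$ is a closed exact Lagrangian. The last assertion follows from the proof of Corollary \ref{cor:general}(3).
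\end{proof}

\subsection{Branes}
Here $\bk=\bZ$.

\begin{proof}[Proof of Corollary \ref{cor:brane}]
Let $\cM\in\Loc(F)$. Since $\Phi$ preserves $\bk$ and commutes with $i_!$, we have
\[
H^*(Q\times F;i_!\cM)\cong H^*(L;i_!\cM).
\]
Poincar\'e duality on $Q$ identifies the left hand side with $H^{*-n}(F;\cM)$. Poincar\'e duality on $L$ identifies the right hand side with $H_{n+m-*}(L;i_!\cM)=H_{n+m-*}(F;\cM)$. This proves the first claim. When $m=0$, it says that all higher homology of $F$ with local coefficients vanishes, so that $F$ is contractible.

If $L$ is simply connected, so are $Q$ and $F$, by Corollary \ref{cor:general}(2). By the duality just proved and \eqref{eq:cochains}, $F$ has finitely generated homology, and the rational cochain algebras of $L$ and $Q\times F$ are quasi-isomorphic. By \cite{CPRW}, commutative differential graded algebras in characteristic zero which are quasi-isomorphic as associative algebras are also quasi-isomorphic as commutative ones. The two spaces therefore have isomorphic minimal models.
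\end{proof}

\appendix

\section{Gradings and relative Spin structures}

We write $B=Q\times N$, and keep the notation of Section \ref{sec:model}.

\begin{lem}\label{lem:admissible}
The Legendrian $\Lambda=L\times_{W_0}C$ is admissible.
\end{lem}

\begin{proof}
For $\bk=\bF_2[u^{\pm1}]$, the classifying map of $\msh_\Lambda$ factors through $B\Pic(\bF_2)\simeq S^1$, whose generating loop is the shift functor. Multiplication by $u$ identifies the shift with the identity on $\bk$-modules. So the classifying map is null-homotopic.

For $\bk=\bZ$, we use the fact that the classifying map factors through the stable Gauss map $\Lambda\to U/O$, which compares $T\Lambda$ with the vertical distribution of $T^*B$ \cite{Jin,NS}. The bundles $TL$, $TQ$, $T^vE$ and $V$ are oriented, hence so are $\Lambda$ and $B$, and the Gauss map lifts to $U/SO$. Since $B\Pic(\bZ)$ is a $2$-type, only the $2$-type of $U/SO$ matters. This is $K(\bZ,1)\times K(\bZ/2,2)$. The two components of the Gauss map are the class of the phase function of $\Lambda$ for the standard complex volume form on $T^*B$, and the class $w_2(T\Lambda)+w_2(TB)$. It suffices to show that both are pulled back from $N\simeq E$.

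The fibres of $\Lambda\to L\times_WE$ are spheres of dimension $m+a\geq3$, so we may check this along the section given by the pole $(0,R)$. There, in terms of \eqref{eq:splitting},
\[
T\Lambda=TL\oplus T^vE\oplus(1+iR)V .
\]
Therefore $w_2(T\Lambda)+w_2(TB)$ is the sum of $w_2(L)+w_2(Q)$ and a class pulled back from $E$. The first summand is pulled back from $W$ by hypothesis.

The complex volume form on $W$ and the complexification of a real volume form on $T^vE\oplus V$ define a complex volume form near $E\subset E'$. With respect to its product with the standard form on $T^*Q$, the phase of $\Lambda$ along the section is a constant multiple of that of $L$, hence null-homotopic. The volume form near $E$ differs from the pullback by $\psi$ of the standard form on $T^*N$ by a non-vanishing function on a tubular neighbourhood of $E$. So the class of the standard phase is pulled back from $E$.
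\end{proof}

\section{Doubling in families}\label{sec:doubling}

For a single untwisted sheaf, Proposition \ref{prop:doubling} is the doubling theorem of \cite[Part 11]{Gu}; see \cite{NS,KL} for $\infty$-categorical treatments. Its proof consists of a local construction followed by an isotopy, and we now run both steps with our coefficients. Let $\bk_0$ be $\bZ$ or $\bF_2$ according to the choice of $\bk$, and let $\varpi\co\Lambda\to B\times\bR$ be the front projection. Recall that $\Lambda$ is analytic and that $\varpi$ has finite fibres.

We quote two local statements over $\bk_0$ from these references.

\begin{enumerate}
\item[(D1)] Near a point $z\in B\times\bR$, each of the finitely many germs of $\Lambda$ over $z$ is the microsupport at infinity of a constructible sheaf $\cE$ of microlocal rank one.
\end{enumerate}

Let $D\cE$ be the germ, along $c=0$, of the sheaf on $B\times\bR\times(0,\infty)$ whose slice at $c$ is the fibre of the canonical map $\cE\to T_{c*}\cE$. It is constructible, and its slice at $c$ is supported between the front and its translate by $c$.

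\begin{enumerate}
\item[(D2)] For two such sheaves, microlocalisation along the untranslated copy of $\Lambda$ identifies the sheaf of germs along $c=0$ of $\sHom(D\cE,D\cE')$ with $\varpi_*\mhom(\cE,\cE')$.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:doubling}]
Locally on $B$, a $\beta$-twisted $Y$-family is a sheaf with values in the fixed $\bk_0$-linear category $\Loc(Y_q)$. Consider the sheaf of categories on $B\times\bR$ whose objects are germs along $c=0$ of twisted families on $B\times\bR\times(0,\infty)$ which are locally of the form
\[
\bigoplus_i D\cE_i\otimes A_i,\qquad A_i\in\Loc(Y_q),
\]
with $\cE_i$ as in (D1). Microlocalisation maps it to the direct image under $\varpi$ of the sheaf of twisted $Y$-families of microsheaves on $\Lambda$.

This functor is locally essentially surjective, because every such microsheaf on the $i$-th germ of $\Lambda$ has the form $\cE_i\otimes A_i$. By constructibility, tensoring two objects with $A$ and $A'$ has the effect of tensoring both sides of (D2) with $\Hom(A,A')$. So the functor is also fully faithful, and hence is an equivalence of sheaves of categories.

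Our family of microsheaves thus lifts to a global section. As the front is compact, this section is represented on $B\times\bR\times(0,c_0)$ for some $c_0>0$. Its slices prove the proposition for all small values $c'$ of $c$.

The Legendrians $\Lambda\cup T_{c''}\Lambda$ are embedded for $c'\leq c''\leq c$. They are therefore traced by a compactly supported contact isotopy of $J^1B$, which we may take to be the identity near $\Lambda$. Subdivide it into short steps. By \cite{GKS}, each step is quantised by an invertible kernel, which moves microsupports by the given contactomorphism. The kernel of a short step is supported in a small neighbourhood of the diagonal of $(B\times\bR)^2$. Such a neighbourhood retracts to the diagonal, so the two pullbacks to it of $Y$, and of $\beta$, are identified. Convolution with the kernel is therefore defined on twisted $Y$-families, and is computed locally on their members. It preserves compactness of supports, and it does not change the microlocalisation along $\Lambda$, near which the isotopy is stationary. Applying the steps in turn completes the proof.
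\end{proof}

\end{document}
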